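\documentclass[10pt,a4paper]{article}
\usepackage{fullpage}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}

\newcommand{\Pred}{\mathrm{Pred}}
\newcommand{\E}{\mathbb{E}}

\title{Tight Time--Space Trade-offs for Searching Compressed Tries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We determine how fast a trie can be searched when it is compressed to far fewer bits than its strings occupy. Consider $n$ binary strings of one $w$-bit word each, and an index of $s$ bits per string. We show that prefix search takes $\Theta(\lg(\lg w/\lg s))$ time for every $s$ between $\Theta(\lg^2 w)$ and $w$, where $\lg x=\log_2(x+2)$ and $n\ge w^{\log w}$. The lower bound holds in the cell-probe model, even if the sorted strings are stored for free. In particular, constant time requires $w^{\Omega(1)}$ bits per string.

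We also settle the query time of monotone minimal perfect hashing, the problem of returning the rank of a string that is known to be in the set. Since 2009 there have been two solutions: constant time with $O(\log w)$ bits per string, and $O(\log w)$ time with the optimal $O(\log\log w)$ bits. We prove that their advantages cannot be combined. From the optimal space all the way up to $\varepsilon\log w$ bits per string, the problem has the same cell-probe complexity as predecessor search.

Both lower bounds come from one lemma, which says that a predecessor search running a constant factor too fast succeeds only with exponentially small probability.
\end{abstract}

\section{Introduction}
The trie of a set $S$ of strings answers two basic questions about a pattern $P$: whether $P$ begins some string of $S$, and where those strings lie in sorted order. Bille, Gawrychowski, G{\o}rtz, Landau, and Weimann~\cite{BGGLW} compressed tries with top trees and found the optimal query time when the pattern can be accessed only through character comparisons. In their model compression is free, in the sense that no amount of extra space makes queries faster.

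With hashing and word operations the situation is different. A trie can then be searched in constant time per word of the pattern. It can also be shrunk to a few bits per string, by dropping the edge labels and keeping the strings elsewhere. Tries of this kind, known as \emph{weak prefix search} structures and \emph{monotone minimal perfect hash functions}, are standard parts of compressed indexes~\cite{BN2014,GGKNP2014,BEGV2018}. For both, the smallest known structure is slower than the fastest one. The question is whether compression really costs time, and how much.

We show that it does, and we give matching upper and lower bounds for both problems. We treat strings that fit in one word, so that reading the pattern is not the bottleneck.

\subsection{Computational Models}
Throughout, $S$ is a set of $n$ binary strings of length $w$, where $w$ is also the word size. We assume $n\ge w$ and $w\ge 2\log n$. Logarithms are binary, $\lg x=\log(x+2)$, and $[q]=\{1,\dots,q\}$. We consider three queries.
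\begin{itemize}
\item A \emph{prefix query} decides whether $P$ is a prefix of a string in $S$.
\item A \emph{weak prefix query} is promised that $P$ is such a prefix. It returns the ranks of the first and the last string that begin with $P$.
\item A \emph{rank query} is promised that $P\in S$. It returns the rank of $P$.
\end{itemize}
An \emph{index} with $s$ bits per string is a data structure of $sn$ bits. A \emph{standalone} index has no other information about $S$. A standalone index for rank queries is a monotone minimal perfect hash function. An index \emph{over the sorted array} may also read an array that lists $S$ in sorted order. The array is not charged to the space, but reading it is charged to the time.

Our lower bounds are in the \emph{cell-probe model}: memory consists of $w$-bit cells, and the query time is the number of cells read. We allow the construction and the queries to share a free random string, and each query need only be correct with probability $2/3$. Hence the lower bounds apply to the word RAM and, by truncating long runs, to expected query time. Our upper bounds have deterministic, worst-case queries.

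\subsection{Previous work}
Alstrup, Brodal, and Rauhe~\cite{ABR2001} answer one-dimensional range queries, and hence prefix queries, in constant time with $O(w)$ bits per string. Belazzougui, Boldi, Pagh, and Vigna~\cite{BBPV2010} introduced weak prefix search. They gave a standalone index with $O(\log w)$ bits per string and $O(\log w)$ time, and proved that this space is optimal. They also gave an index with $O(cw^{1/c}\log w)$ bits per string and $O(c)$ time.

The same authors~\cite{BBPV2009} introduced monotone minimal perfect hashing. They obtained constant time with $O(\log w)$ bits per string, and $O(\log w)$ time with $O(\log\log w)$ bits. Assadi, Farach-Colton, and Kuszmaul~\cite{AFK2023} proved that the latter space is optimal; see also~\cite{Kosolobov2024}. These lower bounds concern space alone. We know of no earlier superconstant lower bound on the query time of either problem.

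P\u{a}tra\c{s}cu and Thorup~\cite{PT2006,PT2007} determined the complexity of predecessor search. In linear space it is $\Theta(\Pred(n,w))$, where
\[
\Pred(n,w)=\min\left\{\rho,\ \frac{\lg w}{\lg(\lg w/\lg\rho)}\right\},
\qquad \rho=\frac{\log n}{\log w}.
\]
This is $\Theta(\log w)$ when $w=\log^{O(1)}n$. Their lower bound does not apply directly to our queries, all of which take constant time in linear space.

Kempa and Kociumaka~\cite{KK2026} recently ruled out constant-time suffix array access in compact space. That is a different problem, in which the data structure is large enough to hold its entire input.

\subsection{Our results}
Our first result is the trade-off for prefix search.

\begin{theorem}\label{thm:prefix}
Let $n\ge w^{\log w}$ and $1\le s\le w$. An index over the sorted array with $s$ bits per string needs $\Omega(\lg(\lg w/\lg s))$ probes for a prefix query. If $s\ge C\lg^2 w$ for a suitable constant $C$, then a standalone index with $s$ bits per string answers weak prefix queries in $O(\lg(\lg w/\lg s))$ time on a word RAM.
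\end{theorem}

A weak prefix query followed by one array access answers a prefix query. Thus both bounds hold for both problems. Constant time needs $w^{\Omega(1)}$ bits per string, as in~\cite{BBPV2010}. With $w^{1/c}$ bits the optimal time is $\Theta(\lg c)$, and with $\Theta(\log^2w)$ bits it is $\Theta(\log\log w)$. Our second result is the trade-off for rank queries.

\begin{theorem}\label{thm:rank}
There is a constant $\varepsilon>0$ such that a monotone minimal perfect hash function with at most $\varepsilon\log w$ bits per string needs $\Omega(\Pred(n,w))$ probes. Conversely, $O(\Pred(n,w))$ probes suffice with $O(\log\log w)$ bits per string.
\end{theorem}

So for $w=\log^{O(1)}n$, either the space per string or the time is $\Omega(\log w)$. The two structures of~\cite{BBPV2009} are both optimal, and nothing is gained in between. The proof also covers the use for which these functions were invented, namely searching a sorted table.

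\begin{theorem}\label{thm:table}
There is a constant $\varepsilon>0$ such that an index over the sorted array that answers rank queries with $t\le\varepsilon\Pred(n,w)$ probes needs $\Omega((\log w)/t)$ bits per string. In particular, if $n=w^{\omega(1)}$, then $\Theta(\log w)$ extra bits per string are necessary and sufficient to locate a string of a sorted array in constant time.
\end{theorem}

Two gaps remain. We do not match the lower bound of Theorem~\ref{thm:prefix} when $s=o(\lg^2w)$, and we do not know whether Theorem~\ref{thm:table} is tight for superconstant $t$.

\subsection{Techniques}
Lower bounds for predecessor search rely on queries that end in a random suffix, which the proof is free to change. Our queries have no such freedom, because they are promised to come from $S$ or can be rejected by hashing. The main idea is that a \emph{small} index cannot take full advantage of this.

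\begin{itemize}
\item Give each string a random suffix. An index with $s$ bits per string cannot memorize the suffixes, so it must rank about a $2^{-s}$ fraction of all possible suffixes correctly. This is an argument in the style of Occam's razor~\cite{BEHW1987}.

\item A string has many prefixes, and the $s$ bits must be shared among them. The index therefore knows almost nothing about the last part of a random prefix, and we may replace that part by random bits.

\item We prove that a fast search identifies such randomized queries only with exponentially small probability. The hard distribution follows round elimination~\cite{MNSW1998}. The idea of publishing a sample of cells and steering a probe into it is due to P\u{a}tra\c{s}cu and Thorup~\cite{PT2006,PT2007}. We need success probabilities as small as $w^{-\Omega(1)}$, and we reach them with importance sampling and a potential function on query-dependent probe budgets.
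\end{itemize}

The upper bounds adapt known tools. For prefix search we use the binary search over scales of Mortensen, Pagh, and P\u{a}tra\c{s}cu~\cite{MPP2005}. For rank queries we combine the tries with signatures from~\cite{BBPV2009} with a predecessor structure.

\subsection{Roadmap}
Section~\ref{sec:prelim} lists the tools we use. Sections~\ref{sec:prefixub} and~\ref{sec:rankub} give the two data structures. Section~\ref{sec:game} defines a search game and proves the main lemma. Section~\ref{sec:ranklb} derives the lower bounds of Theorems~\ref{thm:rank} and~\ref{thm:table}, and Section~\ref{sec:prefixlb} derives that of Theorem~\ref{thm:prefix}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Hashing and Predecessor Search}
We use the following known results.

\begin{lemma}\label{lem:tools}
Let $X$ be a set of $m$ keys of $O(w)$ bits each.
\begin{enumerate}
\item[(a)] A function $X\to\{0,1\}^b$ with $1\le b\le w$ can be stored in $O(mb+w)$ bits and evaluated on $X$ in constant time. On other keys the result is arbitrary~\cite{HT2001}.
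\item[(b)] Rank queries on $X$ can be answered in constant time with $O(m\log w+w)$ bits~\cite{BBPV2009}.
\item[(c)] If $m\le n$, then $O(m)$ words suffice to find the rank of the predecessor of any key with $O(\Pred(n,w))$ probes~\cite{PT2006}.
\end{enumerate}
\end{lemma}

We call the structure in (a) a \emph{retrieval structure}. A $b$-bit \emph{signature} of a key is its value under a universal hash function, so two distinct keys have the same signature with probability $O(2^{-b})$. The hash function takes $O(w)$ bits.

\subsection{Information}
The \emph{distance} between two distributions is their total variation distance.

\begin{lemma}\label{lem:info}
Let $X_1,\dots,X_m$ be independent, let $Z$ take at most $2^p$ values, and let $i\in[m]$ be uniform and independent of these. Replacing $X_i$ by an independent copy changes the distribution of $(i,Z,X_1,\dots,X_i)$ by distance at most $\sqrt{p/m}$.
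\end{lemma}
\begin{proof}
By independence and the chain rule,
$\sum_i I(X_i;Z,X_1,\dots,X_{i-1})=I(X_1,\dots,X_m;Z)\le p$.
The claim follows from Pinsker's inequality and the concavity of the square root.
\end{proof}

\section{An $O(\lg(\lg w/\lg s))$ Time Solution for Prefix Search}\label{sec:prefixub}
In this section a \emph{prefix} means a prefix of a string in $S$. A prefix $v$ is \emph{branching} if it is empty or if both $v0$ and $v1$ are prefixes. The \emph{name} of a prefix is the shortest prefix that begins the same set of strings. There are at most $n$ branching prefixes and at most $2n$ names.

\subsection{Data Structure}
Let $B\ge2$ be a power of two and let $L=\lceil\log_B(w+1)\rceil$. For $0\le i\le L$, let $v^{(i)}$ be $v$ cut down to length $B^i\lfloor |v|/B^i\rfloor$. Every branching prefix $v$ \emph{marks} the pairs $(i,v^{(i)})$ for $0\le i\le L$. A pair is \emph{final} if it is a marked pair $(0,v)$, or if it has the form $(i-1,v^{(i-1)})$ where $v$ is a prefix and $(i,v^{(i)})$ is marked.

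There are $O(BLn)$ final pairs. Indeed, suppose $(i,q)$ is marked by $d$ branching prefixes. For each length below $|q|+B^i$, at most $d+1$ prefixes of that length extend $q$. Hence $(i,q)$ gives rise to at most $B(d+1)\le2Bd$ final pairs. We store three components.

\begin{itemize}
\item A test that decides whether $(i,q)$ is marked, for any prefix $q$. A retrieval structure maps each marked pair to its $\lceil\log w\rceil$-bit signature. Of the $O(nwL)$ unmarked pairs, only $O(nL)$ retrieve their own signature if the hash function is chosen well. A one-bit retrieval structure tells these apart from the marked pairs.

\item A retrieval structure that maps each final pair $(i,q)$ to the length of the name of $q$.

\item A map from names to rank intervals, as in~\cite{BBPV2010}. Let $X$ consist of $S$ and, for every name, its two paddings to length $w$ with zeros and with ones. We store $X$ by Lemma~\ref{lem:tools}(b), along with a bit vector that marks the elements of $S$ in sorted order and supports prefix sums in constant time.
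\end{itemize}
The total space is $O(BLn\log w)=O(Bn\log^2w)$ bits.

\subsection{Searching}
Let $P$ be a prefix. The pair $(L,P^{(L)})$ is marked by the empty prefix. Moreover, a branching prefix that marks $(i,P^{(i)})$ with $i<L$ also marks $(i+1,P^{(i+1)})$. We can therefore find the least $i$ with $(i,P^{(i)})$ marked by binary search. There are two cases.

\begin{description}
\item[Case 1: $i=0$.] The pair $(0,P)$ is final and gives the length of the name of $P$.
\item[Case 2: $i>0$.] The pair $(i-1,P^{(i-1)})$ is final and unmarked. No prefix of $P$ of length at least $|P^{(i-1)}|$ is branching, since it would mark this pair. So $P$ and $P^{(i-1)}$ have the same name, and we retrieve its length.
\end{description}
We cut $P$ down to its name and look up the interval. The time is $O(\lg L)$. If $P$ is not a prefix, we stop within the same time with an arbitrary answer.

Given $s\ge C\lg^2w$, choose the largest $B$ for which the space is at most $sn$. If $s\ge C\lg^3w$, then $\log B=\Omega(\lg s)$ and $L=O(\lg w/\lg s)$. Otherwise $\lg L=O(\lg\lg w)=O(\lg(\lg w/\lg s))$. This proves the upper bound of Theorem~\ref{thm:prefix}.

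\section{An $O(\Pred(n,w))$ Probe Solution for Rank}\label{sec:rankub}
Split $S$ into groups of $w$ consecutive strings, and store the first string of each group by Lemma~\ref{lem:tools}(c). This takes $O(n)$ bits and finds the group of a query with $O(\Pred(n,w))$ probes.

In each group, sample the first string and every $\lceil\log w\rceil$th string after it. For the compacted trie of the samples we store its shape and, for each node, the length and an $O(\log w)$-bit signature of its string. We choose the hash function of the group so that comparing signatures correctly decides, for every node and every string $x$ in the group, whether the node's string is a prefix of $x$. This is possible because there are $O(w^2)$ such comparisons. A group takes $O(w)$ bits and is read with $O(1)$ probes.

To rank $x\in S$, we follow it down this trie. Either $x$ is a sample, or we reach a first node $v$ whose string is not a prefix of $x$. In the latter case, no sample lies strictly between $x$ and one of the two extreme leaves below $v$. A retrieval structure records which leaf this is, together with the difference between its rank and the rank of $x$. The difference is $O(\log w)$ in absolute value, so this takes $O(\log\log w)$ bits per string. This proves the upper bound of Theorem~\ref{thm:rank}.

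\section{Searching with Small Success Probability}\label{sec:game}
From now on $w$ exceeds a large constant. We call integers $k\ge16$ and $r\ge8$ \emph{admissible} if
\begin{equation}\label{eq:adm}
k^{2r}\le w^{1/4}\qquad\text{and}\qquad 16\,r\,e^{2r/k}\log w\le\log n .
\end{equation}
Fix admissible $k$ and $r$, let $h=k^2$, and fix a nonempty finite set $\Omega$, whose elements we call \emph{tails}.

\subsection{The Search Game}
Define
\[
g_r=0,\qquad g_i=\left\lceil\frac{k}{k-1}\,(g_{i+1}+15\log w)\right\rceil\quad(0\le i<r).
\]
Then $g_0\le16re^{2r/k}\log w\le\log n$. Let $q_0=\lfloor n/2^{g_0}\rfloor$, and let $q_i=2^{g_{i-1}-g_i}$ for $1\le i\le r$. Put $K_i=q_0\cdots q_i$ and $N=K_r$. We have $n/2<N\le n$ and $N/K_i=2^{g_i}$. Since $g_i-g_{i+1}\ge g_i/k+15\log w$,
\begin{equation}\label{eq:growth}
K_{i+1}\ \ge\ w^{14}\,(wN/K_i)^{1/k}\,K_i .
\end{equation}
We identify $[K_i]\times[q_{i+1}]$ with $[K_{i+1}]$ in lexicographic order. Define
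\[
Y_r=[q_r]\times\Omega,\qquad Y_i=[q_i]\times Y_{i+1}^h,\qquad
Q_r=[N]\times\Omega,\qquad Q_i=[K_i]\times Y_{i+1}^h .
\]
Under our identification, $Q_{i+1}=[K_i]\times Y_{i+1}$.

We define games $G_r,\dots,G_0$. The game $G_i$ has a random \emph{instance}, and a random \emph{query} in $Q_i$ with a \emph{target} in $[N]$. All random choices below are uniform and independent.

\begin{itemize}
\item An instance of $G_r$ consists of a tail $\theta_j$ for each $j\in[N]$. To draw a query, choose a target $j$ and take $(j,\theta_j)$.

\item For $i<r$, an instance of $G_i$ consists of an instance of $G_{i+1}$ and a \emph{label} $(a_j,u_j)$ for each $j\in[K_i]$. Here we first choose $a_j\in[h]$ and then $u_j\in Y_{i+1}^{a_j-1}$. To draw a query, draw a query $(j,y)$ of $G_{i+1}$, choose a \emph{completion} $v\in Y_{i+1}^{h-a_j}$, and take $(j,u_j,y,v)$. The target is that of $(j,y)$.
\end{itemize}
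In every game the target is uniform and independent of the instance.

A \emph{strategy} for $G_i$ maps each instance to a memory of $wN$ cells and to an \emph{advice} string $z$ of $\lfloor K_i/w^6\rfloor$ bits. Its deterministic query algorithm receives $z$ and a query $x\in Q_i$. It makes at most $\tau(z,x)$ probes, where $\tau$ is a \emph{budget function} with integer values between $0$ and $r/4$. The strategy \emph{wins} if it probes the cell whose address is the target.

\begin{lemma}\label{lem:main}
Every strategy for $G_0$ wins with probability at most $2k^{-r/2}$.
\end{lemma}

By averaging, the same bound holds for a strategy chosen at random independently of the instance.

\subsection{Eliminating Probes}
Let $\Psi_i(t)=k^t(2/k)^{r-i}$ for $t\ge1$, and $\Psi_i(t)=0$ for $t\le0$. For $t\le r/4$ we have $\Psi_i(t)\le w$.

\begin{lemma}\label{lem:potential}
Let $\tilde x$ be uniform in $Q_i$ and independent of the instance. Every strategy for $G_i$ satisfies
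\[
\Pr[\mathrm{win}]\ \le\ \E\,\Psi_i(\tau(z,\tilde x))+\frac{4(r-i+1)}{w^2}.
\]
\end{lemma}

For $i=0$ the right-hand side is at most $k^{r/4}k^{-3r/4}+1/w\le2k^{-r/2}$, which gives Lemma~\ref{lem:main}.

\begin{proof}
We use downward induction on $i$. In $G_r$, a win requires $\tau(z,(j,\theta_j))\ge1$. By Lemma~\ref{lem:info}, replacing $\theta_j$ by an independent tail changes the probability of this event by at most $w^{-3}$. As $\Psi_r(t)\ge1$ for $t\ge1$, the claim holds for $i=r$.

Let $i<r$ and fix a strategy for $G_i$. Write $K=K_i$ and $\Gamma=(wN/K)^{1/k}$. Let $c_z(x)$ be the first address probed on advice $z$ and query $x$, or $1$ if there is no probe. We turn this strategy into one for $G_{i+1}$ that usually skips this probe.

\paragraph{Bad positions.}
For $0\le a\le h$, let $\mu_z(c\mid j,y_1,\dots,y_a)$ be the probability that $c_z(j,y_1,\dots,y_h)=c$ when $y_{a+1},\dots,y_h$ are uniform. For a query $x=(j,y_1,\dots,y_h)$ put
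\[
p_a=\mu_z(c_z(x)\mid j,y_1,\dots,y_a),\qquad
\bar p_a=\max\{K/(wN),\,p_0,\dots,p_a\}.
\]
A position $a\in[h]$ is \emph{bad} for $(z,x)$ if $p_a>\Gamma\bar p_{a-1}$. The sequence $\bar p_a$ is nondecreasing and lies in $[\Gamma^{-k},1]$, and it grows by a factor more than $\Gamma$ at each bad position. Hence at most $k$ of the $h=k^2$ positions are bad.

\paragraph{Sampling cells.}
Draw labels $(a_j,u_j)$ for all $j\in[K]$. For every possible advice $z$, give the address $c$ the weight
\[
\omega_z(c)=\frac{K}{wN}+\sum_{j\in[K]}\ \sum_{a=0}^{a_j-1}\mu_z(c\mid j,u_j[1..a]).
\]
The total weight is at most $(h+1)K$. Let $\pi_z$ be the distribution proportional to $\omega_z$. Draw a list $\mathcal L_z$ of $m=\lceil w^6(h+1)\Gamma K\rceil$ independent samples from $\pi_z$. Note that $m\le w^7\Gamma K/2$.

\paragraph{Choosing completions.}
Consider any $z$ and any $(j,y)\in Q_{i+1}$, and let $\mu(c)=\mu_z(c\mid j,u_j,y)$. Call $c$ \emph{covered} if $\mu(c)\le\Gamma\omega_z(c)$. Define
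\[
W(c)=\begin{cases}
(\text{number of occurrences of $c$ in }\mathcal L_z)\,/\,(m\,\pi_z(c))&\text{if $c$ is covered,}\\
1&\text{otherwise,}
\end{cases}
\]
and let $Z=\sum_c\mu(c)W(c)$. Over the choice of $\mathcal L_z$ we have $\E\,W(c)=1$, and so $\E\,Z=1$. The contribution of the covered addresses to $Z$ is an average of $m$ independent terms. Each term lies in $[0,\Gamma(h+1)K]$ and has mean at most $1$. Therefore $\mathrm{Var}(Z)\le w^{-6}$ and $\E|Z-1|\le w^{-3}$.

If $Z=0$, we say that $(z,j,y)$ \emph{aborts}. Otherwise we choose a completion $v^*$ for $(z,j,y)$, taking each $v$ with probability proportional to $W(c_z(j,u_j,y,v))$. This choice has two properties.

\begin{enumerate}
\item[(A)] If $a_j$ is not bad for $(z,x)$, where $x=(j,u_j,y,v^*)$, then $c_z(x)$ occurs in $\mathcal L_z$. Indeed, for $c=c_z(x)$ we have $\mu(c)=p_{a_j}\le\Gamma\bar p_{a_j-1}\le\Gamma\omega_z(c)$. So $c$ is covered, and $W(c)>0$ because $v^*$ was chosen.

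\item[(B)] Let $f$ map completions to $[0,1]$ without depending on $\mathcal L_z$, and put $f(v^*)=0$ on an abort. Then $|\E f(v^*)-\E f(v)|\le w^{-3}$ for uniform $v$. Indeed, $\E\,W(c)=1$ gives $\E f(v)=\E[Zf(v^*)]$, so the difference is at most $\E|Z-1|$.
\end{enumerate}

\paragraph{The new strategy.}
The labels, lists, and completions are all chosen without seeing an instance of $G_{i+1}$. Each outcome of these choices defines a strategy for $G_{i+1}$, as follows.

Given an instance, add the labels to obtain an instance of $G_i$, and take its memory and its advice $z$. The new advice consists of $z$ and the contents of the cells in $\mathcal L_z$. By~\eqref{eq:growth}, its length is at most
\[
K/w^6+wm\ \le\ w^8\Gamma K\ \le\ K_{i+1}/w^6 .
\]
On a query $(j,y)$ that aborts, the budget is $0$. Otherwise, run the old algorithm on $x=(j,u_j,y,v^*)$. Let $\chi=1$ if $a_j$ is not bad for $(z,x)$, and $\chi=0$ if it is. If $\chi=1$, then by (A) the first probe can be answered from the advice. We can thus use the budget $\max\{0,\tau(z,x)-\chi\}$.

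The new strategy wins whenever the old one wins on $x$, unless the target is in $\mathcal L_z$. The target is uniform and independent of $z$ and the lists, so the latter has probability at most $m/N\le w^{-6}$. Now fix the labels, the instance of $G_{i+1}$, and its query and target, and apply (B) to the event that the old strategy wins. Averaging over all choices gives
\begin{equation}\label{eq:win}
\Pr[\text{old strategy wins}]\ \le\ \Pr[\text{new strategy wins}]+w^{-3}+w^{-6}.
\end{equation}

\paragraph{The potential.}
By induction, the new strategy wins with probability at most $\Phi+4(r-i)/w^2$, where
\[
\Phi=\E\,\Psi_{i+1}(\tau(z,x)-\chi).
\]
Here $x=(j,u_j,y,v^*)$, aborts contribute $0$, and $(j,y)$ is now uniform in $Q_{i+1}$ and independent of the instance and of the choices above.

We make two changes to this experiment. First, we replace $v^*$ by a uniform completion. Since $\Psi_{i+1}\le w$, property (B) shows that this changes $\Phi$ by at most $w^{-2}$. The quantity inside the expectation then depends only on $z$, $j$, the label of $j$, and independent uniform choices. Second, we replace the label of $j$ by an independent copy. There are $K$ independent labels and $z$ has at most $K/w^6$ bits, so by Lemma~\ref{lem:info} this changes $\Phi$ by at most another $w^{-2}$.

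After these changes $z$, $x$, and $a_j$ are independent, and $x$ and $a_j$ are uniform. Given $z$ and $x$, the position $a_j$ is bad with probability at most $1/k$. Since $\Psi_{i+1}(t-1)\le\Psi_{i+1}(t)/k$, we obtain
\[
\Phi\ \le\ \frac2k\,\E\,\Psi_{i+1}(\tau(z,\tilde x))+\frac2{w^2}
\ =\ \E\,\Psi_i(\tau(z,\tilde x))+\frac2{w^2}.
\]
Together with~\eqref{eq:win}, this completes the induction.
\end{proof}

\subsection{From Queries to Strings}\label{sec:encoding}
Written out from left to right, an element of $Q_0$ is a sequence of \emph{fields}. Each field is either a number in some $[q_i]$ or one of $H=h^r$ tails. Fix an instance of $G_0$ and a target $j=(j_0,\dots,j_r)$. Every query with this target begins with the same sequence
\[
j_0,\ u_{j_0},\ j_1,\ u_{(j_0,j_1)},\ \dots,\ j_r,
\]
which we call the \emph{stem} of $j$. The next field is $\theta_j$. All later fields are uniform and independent.

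We encode a query as a bit $0$ followed by its fields. The first field takes $\lceil\log n\rceil$ bits. A number in $[q_i]$ with $i\ge1$ takes exactly $\log q_i$ bits, so a uniform number becomes a uniform bit string. All numbers are encoded in an order-preserving way. The numbers other than the first take at most $D=h^rg_0$ bits in total. The encoding of a tail will be specified later and will depend only on its value and position.

The stems of two targets agree up to the first number $j_i$ in which the targets differ. Hence no encoded stem is a prefix of another, and the encoded stems are sorted by target.

Our hard sets contain one string $x_j$ extending the encoded stem of each $j\in[N]$. We add $n-N$ fixed strings that begin with $1$ and differ from $1^w$. Thus $x_j$ has rank $j$. We call the word $1^w$, which is never in $S$, a \emph{blank}.

\section{Lower Bound for Rank}\label{sec:ranklb}
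We prove the lower bounds of Theorems~\ref{thm:rank} and~\ref{thm:table} together. At least one probe is always needed, so we may assume that $\Pred(n,w)$ exceeds a large constant. We may also assume $s\le w$.

\begin{lemma}\label{lem:params}
There are admissible $k$ and $r$ with $r=\Omega(\Pred(n,w))$ and $k^r\ge w^{1/16}$.
\end{lemma}
\begin{proof}
Let $r=\lfloor c\Pred(n,w)\rfloor$ for a small constant $c>0$, and let $k=\lfloor w^{1/(8r)}\rfloor$. Put $X=2+\lg w/\lg\rho$. Since $r\le c\lg w/\log X$, we have $k\ge X^4\ge16$. It follows that $w^{1/16}\le k^r\le w^{1/8}$.

It remains to show $16re^{2r/k}\le\rho$. If $k\ge r$, this follows from $r\le c\rho$. Otherwise $X^4<r\le\lg w$, which implies $\lg w\le(\lg\rho)^{4/3}$. Also $r/k\le c\lg w/X\le c\lg\rho$. Hence
\[
16re^{2r/k}\le16c(\lg\rho)^{4/3}(\rho+2)^{3c},
\]
which is at most $\rho$ for all $\rho\ge1$ when $c$ is small enough.
\end{proof}

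We use these parameters with a single tail, encoded by the empty string. By~\eqref{eq:adm}, $D\le w^{1/4}g_0\le\sqrt w$. So an encoded query fits in $w$ bits, and we pad it with zeros to that length. Draw an instance of $G_0$. Independently for each $j\in[N]$, let $x_j$ encode a random query with target $j$. This defines $S$.

Suppose an index of $sn$ bits answers rank queries with $t\le r/4-1$ probes. If the index is standalone, let $J=[N]$. Otherwise let $J$ be a uniformly random subset of $[N]$ of size $\lfloor N/(20t)\rfloor\ge N/(40t)$. The \emph{masked memory} holds the sorted array in its first $n$ cells, with the positions in $J$ overwritten by blanks, followed by the index. It has at most $wN$ cells.

The \emph{masked algorithm} runs the query algorithm on this memory for at most $t$ probes, and stops if it reads a blank from the array. If the query algorithm returns a rank, the masked algorithm also probes that array position. We say that a query \emph{hits} $j$ if position $j$ is probed.

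\paragraph{Many strings hit their own position.}
Condition on $j\in J$. With probability at least $2/3$, the query $x_j$ returns $j$ on the true memory. That run does not depend on $J$, so it reads a position of $J\setminus\{j\}$ with probability at most $1/20$. (In the standalone case it reads none.) If it returns $j$ and reads no such position, then $x_j$ hits $j$. Hence the expected number of $j\in J$ such that $x_j$ hits $j$ is at least $|J|/2$.

\paragraph{A small index allows few hits.}
Let $\mathcal F$ consist of the instance, the set $J$, the strings $x_j$ with $j\notin J$, and the shared random string. Given $\mathcal F$, consider any bit string $M\in\{0,1\}^{sn}$ in the place of the index. Let $p_j(M)$ be the probability that a random query with target $j$ hits $j$, and put
\[
p^*=\max_M\frac1N\sum_{j\in[N]}p_j(M).
\]
Storing the masked memory with a maximizing $M$ is a strategy for $G_0$ that ignores its advice. Apart from the instance it depends only on independent random choices. By Lemmas~\ref{lem:main} and~\ref{lem:params},
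\[
\E\,p^*\le2w^{-1/32}.
\]

Let $C_M$ be the number of $j\in J$ such that $x_j$ hits $j$ when $M$ is used. Given $\mathcal F$, this is a sum of independent indicators with mean at most $Np^*$. Thus $\E[e^{\lambda C_M}\mid\mathcal F]\le\exp(e^\lambda Np^*)$ for $\lambda>0$. By Jensen's inequality,
\[
\lambda\,\E\big[\max_MC_M\mid\mathcal F\big]\ \le\ \ln\sum_M\E[e^{\lambda C_M}\mid\mathcal F]\ \le\ sn+e^\lambda Np^*.
\]
The true index is one of the strings $M$. We choose $e^\lambda=w^{1/64}$, average over $\mathcal F$, and use $n<2N$ to get
\[
\frac{\ln w}{64}\cdot\frac{|J|}{2N}\ \le\ 2s+2w^{-1/64}.
\]
For a standalone index $|J|=N$, so $s=\Omega(\log w)$. This completes the proof of Theorem~\ref{thm:rank}. For an index over the sorted array, $|J|\ge N/(40t)$ and $t\le\log w$, so $s=\Omega((\log w)/t)$. Finally, $\Pred(n,w)=\omega(1)$ when $n=w^{\omega(1)}$, and Lemma~\ref{lem:tools}(b) supplies the matching upper bound. This proves Theorem~\ref{thm:table}.

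\section{Lower Bound for Prefix Search}\label{sec:prefixlb}
We now prove the lower bound of Theorem~\ref{thm:prefix}. We use the tails to randomize the length of the pattern, with a different scale for each tail position.

\subsection{The Hard Strings}
Let $k=16$. Let $r$ be the largest integer such that $H=256^r$ and $B=\lceil8000sr\rceil$ satisfy
\[
(B+1)^H\le\sqrt w .
\]
If no $r\ge8$ qualifies, then $\lg w/\lg s=O(1)$ and there is nothing to prove. Otherwise $r=\Omega(\lg(\lg w/\lg s))$. We have $k^{2r}=H\le\log w$ and $16re^{2r/k}\le\log w$. Since $\log n\ge\log^2w$, the parameters are admissible, and $D\le\log^3w$.

Let $\Omega=[B]\times\{0,1\}^w$, and for $\sigma\in[H]$ let $U_\sigma=(D+1)(B+1)^{H-\sigma}$. We encode a tail $(b,\alpha)$ in the $\sigma$th tail position by the first $bU_\sigma$ bits of $\alpha$. All the fields after this tail take at most
\[
D+\sum_{\sigma'>\sigma}BU_{\sigma'}=U_\sigma-1
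\]
bits. The fields before it, followed by $(B+1)U_\sigma$ further bits, take at most $1+\lceil\log n\rceil+D+(B+1)U_1\le w$ bits.

Draw an instance of $G_0$, and write $\theta_j=(b_j,\alpha_j)$. Let $x_j$ be the encoded stem of $j$ followed by $\alpha_j$, cut to $w$ bits. This defines $S$. Note that $S$ does not depend on the numbers $b_j$.

Let $\sigma_j$ be the position of the tail that follows the stem of $j$. Divide the beginning of $\alpha_j$ into \emph{blocks} $\beta_{j,0},\dots,\beta_{j,B}$ of $U_{\sigma_j}$ bits each. All of these blocks are part of $x_j$. A random query with target $j$ is then encoded as
\[
P=(\text{encoded stem of }j)\ \beta_{j,0}\cdots\beta_{j,b_j-1}\ \varphi .
\]
Here $\varphi$ has a random length $d<U_{\sigma_j}$, and given $d$ it consists of fresh uniform bits. Let $P'$ be obtained from $P$ by replacing $\varphi$ with the first $d$ bits of $\beta_{j,b_j}$.

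The pattern $P'$ is a prefix of $x_j$. The pattern $P$ is a prefix of a string in $S$ only if $P=P'$. We have $d>D$ unless $\sigma_j=H$, which has probability $1/H$. Hence
\begin{equation}\label{eq:equal}
\Pr[P=P']\le1/H+2^{-D}\le1/20 .
\end{equation}

\subsection{Winning the Game}
Suppose an index $M$ of $sn$ bits over the sorted array answers prefix queries with $t$ probes, where $1\le t\le r/4$. As before, let $J$ be a uniformly random subset of $[N]$ of size $\lfloor N/(20t)\rfloor\ge N/(40t)$, and form the masked memory. Run the query algorithm on it for at most $t$ probes, stopping at the first blank read from the array. The \emph{outcome} is ``yes'', ``no'', or the position of that blank.

This is a randomly chosen strategy for $G_0$, and it wins if the outcome on $P$ is the target $j$. In the rest of the proof we condition on $j\in J$.

\begin{lemma}\label{lem:hybrid}
The distributions of the outcomes on $P$ and on $P'$ have distance at most $1/20$.
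\end{lemma}
\begin{proof}
Fix the labels, the set $J$, the shared random string, and all bits of the strings $\alpha_i$ except for the blocks $\beta_{i,b}$ with $i\in J$ and $b\in[B]$. This fixes the masked array. The remaining $|J|B$ blocks are independent and uniform, and we order them lexicographically by $(i,b)$. The pair $(j,b_j)$ is uniform in $J\times[B]$ and independent of the blocks and of $M$.

The outcome on $P'$ is determined by $M$, the pair $(j,b_j)$, the blocks up to and including $\beta_{j,b_j}$, and the length $d$. Given $j$, the length $d$ is independent of the other data. Replacing $\beta_{j,b_j}$ in the pattern by an independent copy turns $P'$ into $P$. By Lemma~\ref{lem:info}, the distance is at most
\[
\sqrt{\frac{sn}{|J|B}}\ \le\ \sqrt{\frac{80st}{B}}\ \le\ \frac1{20}.\qedhere
\]
\end{proof}

There are three ways for the outcome on $P$ to differ from $j$.
\begin{description}
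\item[Case 1: the outcome is ``yes''.] The algorithm then gives the same answer on the true memory. So it errs or $P=P'$. By~\eqref{eq:equal}, this has probability at most $1/3+1/20$.

\item[Case 2: the outcome is ``no''.] On $P'$ this outcome is an error on the true memory. By Lemma~\ref{lem:hybrid}, on $P$ it has probability at most $1/3+1/20$.

\item[Case 3: the outcome is in $J\setminus\{j\}$.] The run on the true memory then reads this position too. That run makes at most $t$ probes and does not depend on $J$, so this has probability at most $1/20$.
\end{description}
Hence the outcome is $j$ with probability at least $1/3-3/20>1/6$. Removing the conditioning on $j\in J$, the strategy wins with probability at least
\[
\frac{|J|}{6N}\ \ge\ \frac1{240t}\ \ge\ \frac1{60r}.
\]
Lemma~\ref{lem:main} bounds this probability by $2\cdot4^{-r}$, which is smaller for all $r\ge8$. This contradiction shows that $t>r/4=\Omega(\lg(\lg w/\lg s))$ and completes the proof of Theorem~\ref{thm:prefix}.

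\begin{thebibliography}{99}

\bibitem{ABR2001} S.~Alstrup, G.~S. Brodal, and T.~Rauhe.
Optimal static range reporting in one dimension. In \emph{Proc. STOC}, 2001.

\bibitem{AFK2023} S.~Assadi, M.~Farach-Colton, and W.~Kuszmaul.
Tight bounds for monotone minimal perfect hashing. In \emph{Proc. SODA}, 2023.

\bibitem{BBPV2009} D.~Belazzougui, P.~Boldi, R.~Pagh, and S.~Vigna.
Monotone minimal perfect hashing: searching a sorted table with $O(1)$ accesses. In \emph{Proc. SODA}, 2009.

\bibitem{BBPV2010} D.~Belazzougui, P.~Boldi, R.~Pagh, and S.~Vigna.
Fast prefix search in little space, with applications. In \emph{Proc. ESA}, 2010.

\bibitem{BN2014} D.~Belazzougui and G.~Navarro.
Alphabet-independent compressed text indexing. \emph{ACM Trans. Algorithms}, 10(4), 2014.

\bibitem{BEGV2018} P.~Bille, M.~B. Ettienne, I.~L. G{\o}rtz, and H.~W. Vildh{\o}j.
Time-space trade-offs for Lempel-Ziv compressed indexing. \emph{Theoret. Comput. Sci.}, 713, 2018.

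\bibitem{BGGLW} P.~Bille, P.~Gawrychowski, I.~L. G{\o}rtz, G.~M. Landau, and O.~Weimann.
Top tree compression of tries. In \emph{Proc. ISAAC}, 2019. arXiv:1902.02187.

\bibitem{BEHW1987} A.~Blumer, A.~Ehrenfeucht, D.~Haussler, and M.~K. Warmuth.
Occam's razor. \emph{Inform. Process. Lett.}, 24(6), 1987.

\bibitem{GGKNP2014} T.~Gagie, P.~Gawrychowski, J.~K\"arkk\"ainen, Y.~Nekrich, and S.~J. Puglisi.
LZ77-based self-indexing with faster pattern matching. In \emph{Proc. LATIN}, 2014.

\bibitem{HT2001} T.~Hagerup and T.~Tholey.
Efficient minimal perfect hashing in nearly minimal space. In \emph{Proc. STACS}, 2001.

\bibitem{KK2026} D.~Kempa and T.~Kociumaka.
Cell-probe lower bounds and complexity-preserving reductions for suffix array queries. arXiv:2608.19172, 2026.

\bibitem{Kosolobov2024} D.~Kosolobov.
Simplified tight bounds for monotone minimal perfect hashing. In \emph{Proc. CPM}, 2024.

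\bibitem{MNSW1998} P.~B. Miltersen, N.~Nisan, S.~Safra, and A.~Wigderson.
On data structures and asymmetric communication complexity. \emph{J. Comput. System Sci.}, 57(1), 1998.

\bibitem{MPP2005} C.~W. Mortensen, R.~Pagh, and M.~P\u{a}tra\c{s}cu.
On dynamic range reporting in one dimension. In \emph{Proc. STOC}, 2005.

\bibitem{PT2006} M.~P\u{a}tra\c{s}cu and M.~Thorup.
Time-space trade-offs for predecessor search. In \emph{Proc. STOC}, 2006.

\bibitem{PT2007} M.~P\u{a}tra\c{s}cu and M.~Thorup.
Randomization does not help searching predecessors. In \emph{Proc. SODA}, 2007.

\end{thebibliography}

\end{document}
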